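\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[top=1.3in,bottom=1.3in,left=1in,right=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Question}[Definition]{Question}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cl}{\mathrm{cl}}
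\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\slo}{sl}

\title{Eigenvarieties with infinitely many irreducible components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\paragraph{Abstract.} Coleman and Mazur asked whether the eigencurve has finitely many irreducible components. We show that the corresponding question in higher rank has a negative answer. For $\GL_n$ with $n\geq 3$, for $\GSp_{2g}$ with $g\geq 2$ and for every split simple group of rank at least two, the eigenvariety attached to overconvergent cohomology has infinitely many irreducible components, at every prime and every neat tame level. The same holds at split primes for Bianchi groups and for isotropic unitary groups over $\Q$ in at least three variables. The components that we construct are swept out by critical refinements of Eisenstein classes. They lie over hypersurfaces in the weight space, their classical points are Zariski dense, and their minimal slopes tend to infinity.
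\par}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Among the questions with which R.~Coleman and B.~Mazur open their paper on the eigencurve is whether it has finitely or infinitely many irreducible components \cite[p.~4]{CM98}. The eigencurve is not quasi-compact, so its construction does not suggest either answer. The evidence obtained since then points to finiteness. R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao deduce it from their ghost theorem for the part of the eigencurve attached to a residual representation that is reducible and very generic at $p\geq 11$ \cite[\S 9]{LTXZ}, and L.~Wang treats several non-generic cases in \cite{Wang}.

Eigenvarieties are now available for general groups. Building on the overconvergent cohomology of A.~Ash and G.~Stevens \cite{AS08} and on the work of E.~Urban \cite{Urb11}, D.~Hansen attaches in \cite{Han17} an eigenvariety $\calE\rightarrow\calW$ to every connected reductive group $G$ over $\Q$ that is split at $p$, and to every tame level. The question of Coleman and Mazur applies to each of these spaces.

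\begin{Question}\label{Question}
Does $\calE$ have only finitely many irreducible components?
\end{Question}

The method of \cite{LTXZ} is specific to $\GL_2(\Q_p)$, and we know of no answer in the literature for $\GL_3$, for $\GSp_4$ or for $\GL_2$ over an imaginary quadratic field. We prove that the answer is negative for these groups and for many others.

For a connected reductive group $M$ over $\Q$, let $A_M$ be the maximal $\Q$-split torus in its centre $Z_M$. We call $M$ \textit{cuspidal} if $(M/A_M)_{\R}$ has an anisotropic maximal torus. Our results are collected in the following statement.

\begin{Theorem}\label{Theorem: summary}
Let $p$ be a prime and let $G$ be a connected reductive group over $\Q$, split over $\Q_p$, with $(Z_G/A_G)(\R)$ compact. Assume that
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item the adjoint group of $G$ is $\Q$-simple, of absolute rank at least two;
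\item some proper parabolic $\Q$-subgroup of $G$ has a cuspidal Levi subgroup.
\end{enumerate}
Let $\calE\rightarrow\calW$ be the eigenvariety of $G$ of any neat tame level. Then $\calE$ has infinitely many irreducible components. More precisely, there are a simple root $\alpha$, a constant $b>0$ and irreducible components $\calC_k$, indexed by an infinite arithmetic progression of positive integers $k$, with the following properties (see Theorem \ref{Theorem: components}).
\begin{enumerate}
\item The component $\calC_k$ has dimension $\dim\calW-1$ and lies over the hypersurface
\[
\calW_k:=\{\kappa\in\calW:\ \kappa(\alpha^\vee(z))=z^k\text{ for all }z\in\Z_p^\times\}.
\]
In particular, the $\calC_k$ are pairwise disjoint.
\item The classical points are Zariski dense in $\calC_k$.
\item We have $v_p(U_p(x))\geq (k+1)/b$ at every point $x$ of $\calC_k$.
\end{enumerate}
The assumptions hold for $\GL_n$ with $n\geq3$, for $\GSp_{2g}$ with $g\geq2$ and for all split simple groups of rank at least two. If $F$ is an imaginary quadratic field in which $p$ splits, they also hold for $\Res_{F/\Q}\GL_n$ with $n\geq2$ and for the unitary group of any isotropic Hermitian space over $F$ of dimension at least three (see Corollary \ref{Corollary: examples}).
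\end{Theorem}

Here is the idea of the proof. A $p$-adic family of cusp forms on a Levi subgroup $M$ gives rise to Eisenstein families on $G$, indexed by Kostant representatives. We select two of them that are exchanged by a simple reflection $s=s_\alpha$ and occur in adjacent degrees $q$ and $q-1$. Take a classical member of the first family, of weight $\lambda$, and change its refinement by $s$. The resulting eigensystem $x$ has critical slope. The BGG resolution computes the overconvergent cohomology at $x$ from the first family in weight $\lambda$ and the second family in weight $s\cdot\lambda$. Because of their degrees, both contributions survive in cohomology, and they cancel in the Euler characteristic. The first fact puts $x$ on $\calE$, and the second keeps it off every component of maximal dimension. The slope of $x$ depends only on $k=\langle\lambda,\alpha^\vee\rangle$. Fixing $k$ and varying the other coordinates of $\lambda$ therefore produces a component of dimension $\dim\calW-1$.

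\subsection{Some remarks}
We first explain how the argument relates to earlier work.
\begin{enumerate}
\item The combination of Franke's description of automorphic cohomology with the locally analytic BGG resolution is due to Urban \cite{Urb11}. The idea of computing an overconvergent Euler characteristic at a critical Eisenstein point comes from C.~Skinner and Urban \cite{SU06} (see also \cite[\S 5]{Urb11}). They treat situations in which this number is non-zero, and obtain cuspidal deformations of maximal dimension. We use situations in which it vanishes.

\item For $\GL_2$ over $\Q$, the two contributions above occur in the same degree. Accordingly, a critical Eisenstein series lies on a cuspidal branch of the eigencurve; see \cite{BC06} and \cite{Bel12}. Hypothesis (H1) excludes this case.

\item For groups with discrete series, the eigenvariety of \cite{Urb11} is equidimensional of dimension $\dim\calW$. Theorem \ref{Theorem: summary} shows that, under its assumptions, $\calE$ has infinitely many further components. These attain J.~Newton's lower bound for the dimension of a component \cite[Appendix B]{Han17}. Part 3 of the theorem contrasts with the behaviour of the eigencurves studied in \cite{LWX17}, on which slopes tend to zero towards the boundary of the weight space.
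\end{enumerate}
The theorem leaves the following questions untouched.
\begin{enumerate}[resume]
\item Our components are of Eisenstein origin. We prove nothing about the number of components of maximal dimension, about the part of $\calE$ attached to a non-Eisenstein residual eigensystem, or about the eigencurve itself.

\item Hypothesis (H2) fails for restrictions of scalars from number fields with infinitely many units. Our argument does not apply to these groups, since it starts from Eisenstein families that vary over an open subset of $\calW$.
\end{enumerate}

\paragraph{Outline of the paper.} Section 2 recalls the properties of overconvergent cohomology that we need. In Section 3, we compute the cohomology of bounded slope in generic algebraic weights and deduce a criterion for a point to avoid the components of maximal dimension. The components $\calC_k$ are constructed in Section 4.

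\paragraph{Notations and conventions.}
\begin{enumerate}
\item[$\bullet$] We fix a prime $p$ and an isomorphism $\overline{\Q}_p\simeq\C$. The valuation is normalised by $v_p(p)=1$, and $|\cdot|$ is the complex absolute value.
\item[$\bullet$] Points of rigid spaces are $\overline{\Q}_p$-points. We make finite extensions of the coefficient field when convenient. Irreducible components are taken in the sense of \cite{Con99}.
\item[$\bullet$] A \textit{progression} in a lattice $X$ is a subset $\mu+NX$ with $\mu\in X$ and $N\in\Z_{>0}$.
\item[$\bullet$] A statement holds for \textit{almost all} elements of a subset of $X$ if the exceptions lie in finitely many affine hyperplanes. A progression meets every translate of a non-empty open cone of $X_{\R}$ outside any such finite union.
\end{enumerate}

\section{Overconvergent cohomology and the eigenvariety}

Throughout the paper, $G$ is a connected reductive group over $\Q$, split over $\Q_p$, with $(Z_G/A_G)(\R)$ compact. Hypotheses (H1) and (H2) are only used in Section 4.

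\subsection{Groups and locally symmetric spaces}
Fix a minimal parabolic $\Q$-subgroup $P_0$ with Levi subgroup $M_0$. A \textit{standard Levi subgroup} is the Levi subgroup $M\supset M_0$ of a parabolic $\Q$-subgroup $P\supset P_0$. Over $\Q_p$, fix a split maximal torus $T\subset M_0$ and a Borel subgroup $B$ with $T\subset B\subset P_0$. Every Borel pair over $\Q_p$ is conjugate to this one. Let $I\subset G(\Q_p)$ be an Iwahori subgroup attached to $(B,T)$. We use the following notation.
\begin{enumerate}
\item[$\bullet$] $X$ and $X^\vee$ are the character and cocharacter lattices of $T$, $\Delta$ is the set of simple roots, $\rho$ is half the sum of the positive roots, and $W$ is the Weyl group. We put $w\cdot\lambda=w(\lambda+\rho)-\rho$. The fundamental coweights $\varpi_\gamma^\vee$, for $\gamma\in\Delta$, are taken in the $\Q$-span of the coroots.
\item[$\bullet$] For a standard Levi subgroup $M$, the objects $\Delta_M$, $\rho_M$ and $W_M$ have the obvious meaning. The Kostant representatives of $W_M\backslash W$ form the set $W^M=\{w\in W: w^{-1}\Delta_M>0\}$. We put $\fa_M=X_*(A_M)_{\Q}\subset X^\vee_{\Q}$. Since $M$ is the centraliser of $A_M$, the roots vanishing on $\fa_M$ are those of $M$, and the pointwise stabiliser of $\fa_M$ in $W$ is $W_M$.
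\item[$\bullet$] The absolute Galois group of $\Q$ acts on the based root datum. Let $\Gamma_M$ be the finite group generated by this action and $W_M$. It permutes the positive roots outside $M$, and its fixed space in $X^\vee_{\Q}$ is $\fa_M$.
\item[$\bullet$] We identify $X_{\Q}$ with $X^\vee_{\Q}$ through a $\Gamma_G$-invariant positive definite form $(\cdot,\cdot)$. The orthogonal projection $\pr_M$ onto $\fa_M$ is then the average over $\Gamma_M$. The $\Q$-rational characters of $M$ vanish on $\ker\pr_M$.
\end{enumerate}

Let $C_\infty$ be the identity component of a maximal compact subgroup of $G(\R)$, and let $K^p\subset G(\A_f^p)$ be a neat compact open subgroup. For a standard Levi subgroup $M$ with parabolic subgroup $P$, let $C_\infty^M$ and $K^p_{M,g}$ be the images in $M$ of $C_\infty\cap P(\R)$ and of $gK^pg^{-1}\cap P(\A_f^p)$. Put $I_M=I\cap M(\Q_p)$ and
\[
Y_M:=\bigsqcup_{g\in P(\A_f^p)\backslash G(\A_f^p)/K^p} M(\Q)\backslash M(\A)/C^M_\infty A_M(\R)^\circ K^p_{M,g}I_M .
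\]
This is a finite union of arithmetic quotients of neat level, and $Y:=Y_G$ is the space used in \cite{Han17}.

A cuspidal standard Levi subgroup $M$ satisfies our standing assumptions on $G$, and the definition of $Y_M$ is transitive in $M$. Nothing below requires $C_\infty$ to be connected. Consequently, \textit{the results of Sections 2 and 3 also apply to $(M,Y_M)$ in place of $(G,Y)$}. We indicate this by a subscript $M$.

\subsection{Hecke operators at \texorpdfstring{$p$}{p}}
The weight space $\calW$ is the rigid space of continuous characters of $T(\Z_p)$, and we regard $X$ as a subset of it. Our assumption on the centre and the neatness of $K^p$ give $Z_G(\Q)\cap K^pI=1$, so $\calW$ is also the weight space of \cite{Han17}. For $\kappa\in\calW$, let $D_\kappa$ be the module of locally analytic distributions of weight $\kappa$ \cite[\S 2.2]{Han17}. For dominant $\lambda\in X$, there is a surjection from $D_\lambda$ onto the algebraic representation $V_\lambda$ of highest weight $\lambda$.

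For dominant $\xi\in X^\vee$, let $U_\xi$ be the Hecke operator of $\xi(p)^{-1}$, normalised as usual so that $\xi(p)^{-1}$ fixes the highest weight vector of the coefficient module. In terms of the smooth action of $G(\Q_p)$ on classical cohomology, this means
\begin{equation}\label{eq: normalisation}
U_\xi=p^{\langle\lambda+\rho,\xi\rangle}\theta_\xi\quad\text{on }H^\bullet(Y,V_\lambda),\qquad\text{where }\theta_\xi:=p^{-\langle\rho,\xi\rangle}[I\xi(p)^{-1}I].
\end{equation}
The $\theta_\xi$ are Bernstein's elements of the Iwahori--Hecke algebra. They are invertible, and we extend $\xi\mapsto\theta_\xi$ multiplicatively to $X^\vee$. Fix a strictly dominant $\xi_+$ and put $U_p:=U_{\xi_+}$. On the finite slope part of overconvergent cohomology, $\xi\mapsto U_\xi$ likewise extends to an action of $X^\vee$.

The eigencharacters of these actions lie in $\widehat{T}:=\Hom(X^\vee,\overline{\Q}_p^\times)$, on which $W$ acts. For $\mu\in\frac12X$, define $p^\mu\in\widehat T$ by $p^\mu(\xi)=p^{\langle\mu,\xi\rangle}$. The \textit{slope} $\slo(u)\in X_{\Q}$ of $u\in\widehat T$ is given by $\langle\slo(u),\xi\rangle=v_p(u(\xi))$.

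\begin{Definition}
We denote by $H^i(\kappa,u)$ and $H^i_{\cl}(\lambda,u)$ the generalised $u$-eigenspaces, over $\overline{\Q}_p$, of $H^i(Y,D_\kappa)$ and $H^i(Y,V_\lambda)$. Their dimensions, which are finite, are $h^i(\kappa,u)$ and $h^i_{\cl}(\lambda,u)$. The dimension of the generalised $u$-eigenspace of the cuspidal cohomology $H^i_{\cusp}(Y,V_\lambda)$ is $c^i(\lambda,u)$. We put
\[
e(\kappa,u):=\sum_i(-1)^ih^i(\kappa,u).
\]
A subset of $\widehat T$ in place of $u$ indicates the sum over its elements.
\end{Definition}

The operators $U_\xi$ with $\xi$ dominant preserve integral distributions. Hence
\begin{equation}\label{eq: integrality}
H^\bullet(\kappa,u)\neq0\quad\Longrightarrow\quad\slo(u)\in\sum_{\gamma\in\Delta}\Q_{\geq0}\,\gamma .
\end{equation}

We shall recognise Eisenstein classes by the roots of unity among their eigenvalues. Fix $n\geq1$ such that $a^n\in K^p_{M,g}$ for all standard $M$, all $g$ and all $a\in A_M(\widehat{\Z}^p)$. Fix also a finite $W$-stable subset $\Sigma\subset X^\vee$ such that $\Sigma_M:=\Sigma\cap\fa_M$ spans $\fa_M$ for every standard $M$. We keep the same $n$ and $\Sigma$ when passing to a Levi subgroup.

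\begin{Definition}
The \textbf{type} of $u\in\widehat T$ is $\tau(u):=\{\xi\in\Sigma: u(\xi)^n=1\}$. For $\nu\in X_{\Q}$ and $\sigma\subset\Sigma$, we put
\[
S(\nu,\sigma):=\{u\in\widehat T:\ \slo(u)=\nu,\ \tau(u)=\sigma\}.
\]
\end{Definition}

Note that $\tau(wu)=w\tau(u)$ for $w\in W$. If $\xi\in X_*(A_G)$, then $\xi(p)$ acts trivially on the coefficient modules in our normalisation. Moreover, the central element $\xi(p)^n\in G(\Q)$ has its component away from $p$ in $A_G(\R)^\circ K^p$. It follows that $U_\xi^n=1$, so
\begin{equation}\label{eq: centre}
H^\bullet(\kappa,u)\neq0\ \text{ or }\ H_{\cl}^\bullet(\lambda,u)\neq0\quad\Longrightarrow\quad\tau(u)\supset\Sigma_G .
\end{equation}

\begin{Theorem}[{\cite[Theorems 3.3.10 and 4.4.1]{Urb11}; see also \cite{Jon11}}]\label{Theorem: BGG}
For dominant $\lambda\in X$ and $u\in\widehat T$, the locally analytic BGG resolution gives a spectral sequence
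\[
E_1^{-a,j}=\bigoplus_{\ell(w)=a}H^j(w\cdot\lambda,\ u\,p^{w\cdot\lambda-\lambda})\ \Longrightarrow\ H^{j-a}_{\cl}(\lambda,u),
\]
whose edge map is induced by $D_\lambda\rightarrow V_\lambda$.
\end{Theorem}

The resolution is local at $p$, and this statement needs no assumption on $G(\R)$.

\begin{Corollary}\label{Corollary: control}
Let $\lambda\in X$ be dominant and let $u\in\widehat T$. For $\gamma\in\Delta$, consider the inequality
\[
\langle\slo(u),\varpi^\vee_\gamma\rangle\leq\langle\lambda,\gamma^\vee\rangle .
\]
\begin{enumerate}
\item If it holds for all $\gamma$, then $H^i(\lambda,u)\simeq H^i_{\cl}(\lambda,u)$ for all $i$.
\item If it holds for all $\gamma$ other than a simple root $\alpha$, then with $k=\langle\lambda,\alpha^\vee\rangle$ there is a long exact sequence
\[
\cdots\rightarrow H^{i-1}_{\cl}(\lambda,u)\rightarrow H^i(s_\alpha\cdot\lambda,\ u\,p^{-(k+1)\alpha})\rightarrow H^i(\lambda,u)\rightarrow H^i_{\cl}(\lambda,u)\rightarrow\cdots .
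\]
\end{enumerate}
\end{Corollary}
\begin{proof}
If $s_\gamma$ occurs in a reduced expression of $w$, then $w\geq s_\gamma$ in the Bruhat order. Thus $s_\gamma\cdot\lambda-w\cdot\lambda$ is a sum of positive roots, and $\langle\lambda-w\cdot\lambda,\varpi_\gamma^\vee\rangle\geq\langle\lambda,\gamma^\vee\rangle+1$. If the inequality in the statement holds for $\gamma$, then \eqref{eq: integrality} shows that $w$ does not contribute to the spectral sequence. Only $w=1$ remains in the first case, and only $w=1,s_\alpha$ in the second.
\end{proof}

The next lemma changes the refinement of a classical eigenclass.

\begin{Lemma}\label{Lemma: intertwining}
Let $\lambda\in X$ be dominant, let $\alpha\in\Delta$ and put $k=\langle\lambda,\alpha^\vee\rangle$. If $u'\in\widehat T$ satisfies $\langle\slo(u'),\alpha^\vee\rangle+k>0$, then
\[
h^i_{\cl}(\lambda,\ u'p^{(k+1)\alpha})=h^i_{\cl}(\lambda,\ s_\alpha u')\quad\text{for all }i.
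\]
\end{Lemma}
\begin{proof}
The Iwahori--Hecke algebra acts on $H^i(Y,V_\lambda)$. Put $\psi=u'p^{-s_\alpha(\lambda+\rho)}$. By \eqref{eq: normalisation}, the two spaces to be compared are the generalised eigenspaces of the $\theta_\xi$ for $\psi$ and for $s_\alpha\psi$. Bernstein's relations provide an element $\iota$ of the Iwahori--Hecke algebra such that $\iota\theta_\xi=\theta_{s_\alpha\xi}\iota$ for all $\xi$, and such that $\iota^2$ is a unit multiple of $(1-p\theta_{\alpha^\vee})(1-p\theta_{-\alpha^\vee})$; see \cite[\S 1]{HKP10}. Since
\[
v_p(\psi(\alpha^\vee))=\langle\slo(u'),\alpha^\vee\rangle+k+1>1,
\]
we have $\psi(\alpha^\vee)\neq p^{\pm1}$. Hence $\iota$ is an isomorphism between the two spaces.
\end{proof}

\subsection{Variation with the weight}
By a \textit{ball} around $\kappa_0\in X$ we mean the closed polydisc $\Omega\subset\calW$ of characters $\kappa_0\exp\langle z,\log(\cdot)\rangle$ with $z\in X\otimes p^a\overline{\Z}_p$, for some large integer $a$. It contains the progression $\kappa_0+(p-1)p^aX$, on which $z=\kappa-\kappa_0$.

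We use the following properties of the eigenvariety \cite[Theorem 1.1.2, \S 3.1 and \S 4.3]{Han17}. The choice of Hecke operators away from $p$ plays no role in our argument.
\begin{enumerate}
\item[$\bullet$] The points of $\calE$ above $\kappa$ are the finite slope eigensystems in $H^\bullet(Y,D_\kappa)$. Each point thus has a \textit{character} $u\in\widehat T$, and a point of weight $\kappa$ and character $u$ exists if and only if $H^\bullet(\kappa,u)\neq0$. A point is \textit{classical} if its weight is a dominant $\lambda\in X$ and its eigensystem occurs in $H^\bullet(Y,V_\lambda)$.
\item[$\bullet$] Let $h\in\Q_{\geq0}$ and let $\Omega$ be a sufficiently small ball around $\kappa_0$. The locus $\calE_{\Omega,h}$ above $\Omega$ on which $v_p(U_p)\leq h$ is an open affinoid, finite over $\Omega$. There is a perfect complex $C^\bullet$ of $\scrO(\Omega)$-modules, with a Hecke action up to homotopy, whose fibre $C^\bullet_\kappa$ at each $\kappa\in\Omega$ computes $H^\bullet(Y,D_\kappa)^{\leq h}$.
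\end{enumerate}

\begin{Lemma}\label{Lemma: local}
Let $\kappa_0\in X$ and $u_0\in\widehat T$. There are a neighbourhood $N$ of $u_0$ in $\widehat T$ and a ball $\Omega$ around $\kappa_0$ such that
\begin{enumerate}
\item $\slo(u)=\slo(u_0)$ and $\tau(u)\subset\tau(u_0)$ for all $u\in N$;
\item $e(\kappa,N)=e(\kappa_0,u_0)$ for all $\kappa\in\Omega$;
\item the points of $\calE$ with weight in $\Omega$ and character in $N$ form an open affinoid that is finite over $\Omega$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Take $h\geq v_p(u_0(\xi_+))$, and take $\Omega$ and $C^\bullet$ as above. Let $R$ be the $\scrO(\Omega)$-algebra generated by the $U_\xi$ in the endomorphisms of $C^\bullet$ up to homotopy. It is commutative and finite, and each point of $\Sp R$ has a weight and a character. Choose a small polydisc $N$ around $u_0$ that satisfies part 1 and contains no character other than $u_0$ from the fibre of $\Sp R$ over $\kappa_0$.

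The preimages of small balls form a fundamental system of neighbourhoods of this fibre. After shrinking $\Omega$, the locus in $\Sp R$ with character in $N$ is therefore open and closed. The corresponding idempotent cuts out a union of connected components of $\calE_{\Omega,h}$, which proves part 3. It also cuts out a direct summand of $C^\bullet$ in the derived category. This summand is perfect, and its fibre at $\kappa$ computes $H^\bullet(\kappa,N)$. The Euler characteristic of a perfect complex is constant on the connected space $\Omega$, which proves part 2.
\end{proof}

\begin{Lemma}\label{Lemma: constancy}
Let $S=S(\nu,\sigma)$. Every progression $\Lambda\subset X$ contains a progression on which all the functions $\kappa\mapsto h^i(\kappa,S)$ are constant.
\end{Lemma}
\begin{proof}
Work over a small ball $\Omega$ around a point of $\Lambda$, with $h\geq\langle\nu,\xi_+\rangle$. As in the previous proof, we may assume that the characters of slope $\nu$ cut out a direct summand $C_\nu^\bullet$ of $C^\bullet$. Over the fraction field of $\scrO(\Omega)$, apply the Fitting decomposition to the commuting operators $U_\xi^n-1$, for $\xi\in\Sigma$, on $H^i(C^\bullet_\nu)$. Spreading out, we find a non-zero $f\in\scrO(\Omega)$ such that
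\[
H^i(C^\bullet_\nu)[1/f]=\bigoplus_{\sigma'\subset\Sigma}H^i_{\sigma'}\quad\text{for all }i,
\]
where $H^i_{\sigma'}$ is free, and $U_\xi^n-1$ is nilpotent on it for $\xi\in\sigma'$ and invertible on it for $\xi\notin\sigma'$.

If $f(\kappa)\neq0$, then cohomology commutes with specialisation at $\kappa$, and $h^i(\kappa,S)$ is the rank of $H^i_\sigma$. The set $\Lambda\cap\Omega$ is Zariski dense in $\Omega$, so $f$ is non-zero at one of its points. By continuity, $f$ has no zero on a sufficiently small progression through that point.
\end{proof}

\section{Eisenstein cohomology in generic weights}

\subsection{Cuspidal cohomology}
For a standard Levi subgroup $M$ and an $M$-dominant weight $\mu$, let $V^M_\mu$ be the representation of $M$ of highest weight $\mu$. If $M$ is cuspidal, put $q_M=\frac12\dim Y_M$.

\begin{Lemma}\label{Lemma: cuspidal}
Let $M$ be a standard Levi subgroup. The following statements hold for almost all $M$-dominant $\mu\in X$.
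\begin{enumerate}
\item If $H^i_{\cusp}(Y_M,V^M_\mu)\neq0$, then $M$ is cuspidal and $i=q_M$.
\item If $c^i_M(\mu,u)\neq0$, then $\tau(u\,p^{w\cdot\mu-\mu})=\Sigma_M$ for every $w\in W_M$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Cuspidal representations are unitary on the common kernel $M(\R)^1$ of the absolute values of the rational characters of $M$. Thus non-zero cuspidal cohomology forces $V_\mu^M$ to be conjugate self-dual on the Lie algebra of $M(\R)^1$ \cite[II.6.12]{BW00}. This is a linear condition on $\mu$, and it is vacuous only if $M(\R)^1$ has a compact Cartan subgroup, that is, only if $M$ is cuspidal. If $M$ is cuspidal and $\mu$ is regular, then the unitary representations with cohomology belong to the discrete series \cite{VZ84}, and their cohomology lies in the middle degree \cite[II.5]{BW00}. This proves part 1.

For part 2, put $u'=u\,p^{w\cdot\mu-\mu}$. The roots of $M$ vanish on $\fa_M$, so $u'$ agrees with $u$ on $X_*(A_M)$. As in \eqref{eq: centre}, it takes values in the $n$-th roots of unity there. Now let $\xi\in\Sigma\smallsetminus\Sigma_M$. Write a positive multiple of $\xi$ as $\xi'+\xi''$, with $\xi'\in X_*(A_M)$ and $0\neq\xi''\in X^\vee\cap\ker\pr_M$. It suffices to show that $|u'(\xi'')|\neq1$.

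By \eqref{eq: normalisation} we have $u'=\psi\,p^{w(\mu+\rho_M)}$, where $\psi$ is an eigencharacter of the Bernstein elements on the Iwahori invariants of a cuspidal representation $\pi$ of $M(\A)$. A twist of $\pi$ by real powers of absolute values of rational characters is unitary, and this twist does not change $\psi(\xi'')$. On a unitary representation, $\theta_{\xi''}$ and $\theta_{-\xi''}$ have operator norms bounded by their $L^1$-norms. Hence
\[
\frac{\log|u'(\xi'')|}{\log p}=\langle\mu+\rho_M,w^{-1}\xi''\rangle+O(1),
\]
with a bound independent of $\mu$ and $\pi$. The lattice points on which a non-zero rational linear form is bounded by a given constant lie in finitely many hyperplanes. There are finitely many pairs $(\xi,w)$, so part 2 follows.
\end{proof}

\subsection{A multiplicity formula}
For dominant $\lambda$ and a standard Levi subgroup $M$, put
\[
W^M(\lambda):=\{w\in W^M:\ (\pr_M(w(\lambda+\rho)),\gamma)<0\text{ for all }\gamma\in\Delta\smallsetminus\Delta_M\}.
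\]
In particular, $W^G(\lambda)=\{1\}$. We write $H^\bullet(\widetilde Y_M,\cdot)$ for the direct limit, over all compact open subgroups $K\subset M(\A_f)$, of the cohomology of $M(\Q)\backslash M(\A)/C_\infty^MA_M(\R)^\circ K$.

\begin{Theorem}[{\cite[Theorem 19]{Fra98}; see also \cite{LS04}}]\label{Theorem: Franke}
For almost all dominant $\lambda$ and all $i$, the $G(\A_f)$-module $H^i(\widetilde Y_G,V_\lambda)$ has a finite filtration with graded pieces
\[
\Ind_{P(\A_f)}^{G(\A_f)}H^{i-\ell(w)}_{\cusp}(\widetilde Y_M,V^M_{w\cdot\lambda}),
\]
indexed by the standard Levi subgroups $M$ and the elements $w\in W^M(\lambda)$. The induction is unnormalised.
\end{Theorem}

Franke proves this for regular highest weights, with an additional convention when one of the numbers $(\pr_M(w(\lambda+\rho)),\gamma)$ vanishes. Since $\pr_M\gamma\neq0$, this only happens on finitely many hyperplanes, which we discard.

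\begin{Corollary}\label{Corollary: multiplicity}
For almost all dominant $\lambda$, and for all $u\in\widehat T$ and all $i$, we have
\begin{equation}\label{eq: multiplicity}
h^i_{\cl}(\lambda,u)=\sum_{M}\ \sum_{w\in W^M(\lambda)}\ \sum_{v\in W^M}c_M^{i-\ell(w)}\bigl(w\cdot\lambda,\ (vu)\,p^{w\cdot\lambda-v\cdot\lambda}\bigr),
\end{equation}
where $M$ runs over the cuspidal standard Levi subgroups.
\end{Corollary}
\begin{proof}
Take $K^p$-invariants in Theorem \ref{Theorem: Franke}. Each graded piece becomes $\Ind_{P(\Q_p)}^{G(\Q_p)}\pi$ for an admissible representation $\pi$ of $M(\Q_p)$ with $\pi^{I_M}=H^{i-\ell(w)}_{\cusp}(Y_M,V^M_{w\cdot\lambda})$.

The $I$-invariants of an admissible representation are the $T(\Z_p)$-invariants of its normalised Jacquet module for the Borel subgroup opposite to $B$, and $\theta_\xi$ corresponds to $\xi(p)^{-1}$ \cite[\S 2]{Cas80}. We apply the geometric lemma \cite[2.12]{BZ77}. It shows that the multiplicity of an eigencharacter $\psi$ of the $\theta_\xi$ in $(\Ind\pi)^I$ is the sum, over $v\in W^M$, of the multiplicities of $(v\psi)\,p^{\rho-\rho_M}$ in $\pi^{I_M}$. The factor $p^{\rho-\rho_M}$ appears because the induction is unnormalised.

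Now take $\psi=u\,p^{-\lambda-\rho}$. By \eqref{eq: normalisation} for $M$, the corresponding eigencharacter of the $U_\xi$ on $\pi^{I_M}$ is
\[
(v\psi)\,p^{\rho-\rho_M}\,p^{w\cdot\lambda+\rho_M}=(vu)\,p^{w\cdot\lambda-v\cdot\lambda}.
\]
Finally, Lemma \ref{Lemma: cuspidal} removes the non-cuspidal $M$ for almost all $\lambda$.
\end{proof}

Once the slope is fixed, at most one term of \eqref{eq: multiplicity} is non-zero.

\begin{Proposition}\label{Proposition: bounded slope}
Fix $\nu\in X_{\Q}$. The following statements hold for almost all dominant $\lambda$ and all $u$ of slope $\nu$.
\begin{enumerate}
\item If $H^\bullet(\lambda,u)\neq0$, then $\tau(u)=w^{-1}\Sigma_M$ for some cuspidal standard Levi subgroup $M$ and some $w\in W^M(\lambda)$.
\item If $\tau(u)=w^{-1}\Sigma_M$ for such a pair $(M,w)$, then
\[
h^i(\lambda,u)=c_M^{i-\ell(w)}(w\cdot\lambda,wu).
\]
This number vanishes unless $i=q_M+\ell(w)$.
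\end{enumerate}
\end{Proposition}
\begin{proof}
For almost all $\lambda$, Corollary \ref{Corollary: control} gives $h^i(\lambda,u)=h^i_{\cl}(\lambda,u)$. Suppose that the term $(M,w,v)$ of \eqref{eq: multiplicity} is non-zero. By \eqref{eq: centre} for $M$, we have
\[
\langle v\nu,\xi\rangle+\langle\lambda+\rho,\ w^{-1}\xi-v^{-1}\xi\rangle=0\quad\text{for all }\xi\in\Sigma_M .
\]
For almost all $\lambda$, this forces $w^{-1}\xi=v^{-1}\xi$ for all $\xi\in\Sigma_M$. Then $vw^{-1}\in W_M$, so $v=w$. The term is therefore $c_M^{i-\ell(w)}(w\cdot\lambda,wu)$, and Lemma \ref{Lemma: cuspidal} gives $\tau(u)=w^{-1}\Sigma_M$ and $i=q_M+\ell(w)$.

It remains to show that a pair $(M,w)$ with $w\in W^M(\lambda)$ is determined by $\lambda$ and the span $\fa=w^{-1}\fa_M$ of $w^{-1}\Sigma_M$. Let $\eta$ be the orthogonal projection of $-(\lambda+\rho)$ onto $\fa$. Then $w\eta=-\pr_M(w(\lambda+\rho))$ is dominant, and the simple roots orthogonal to it are exactly those in $\Delta_M$. The orbit $W\eta$ has only one dominant element, so $\eta$ determines $M$. The stabiliser of $w\eta$ is $W_M$, so $\eta$ also determines the coset $W_Mw$, and hence $w$.
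\end{proof}

\subsection{Components of maximal dimension}
We need two facts about components of dimension $\dim\calW$. The first is a criterion for avoiding them.

\begin{Proposition}\label{Proposition: criterion}
Let $\kappa\in X$ and $u\in\widehat T$. Suppose that $\tau(u)$ contains no set $w^{-1}\Sigma_M$ with $w\in W$ and $M\neq G$ a cuspidal standard Levi subgroup. Then one of the following holds.
\begin{enumerate}
\item We have $e(\kappa,u)=0$, and no point of weight $\kappa$ and character $u$ lies on a component of $\calE$ of dimension $\dim\calW$.
\item The group $G$ is cuspidal and $(-1)^{q_G}e(\kappa,u)>0$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Apply Lemma \ref{Lemma: local} to $(\kappa,u)$. It gives $N$, $\Omega$ and an open affinoid $\calV\subset\calE$, finite over $\Omega$. Choose a dominant $\lambda\in X\cap\Omega$ for which Proposition \ref{Proposition: bounded slope} holds with $\nu=\slo(u)$. The types of the elements of $N$ are contained in $\tau(u)$. Hence only $M=G$ can contribute to $H^\bullet(\lambda,N)$.

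If $H^\bullet(\lambda,N)\neq0$, then $G$ is cuspidal and this cohomology lies in degree $q_G$. Since $e(\kappa,u)=e(\lambda,N)$, we are in the second case. If $H^\bullet(\lambda,N)=0$, then $e(\kappa,u)=0$ and the finite map $\calV\rightarrow\Omega$ misses $\lambda$. Its image is then a proper closed analytic subset of the irreducible space $\Omega$. Thus $\dim\calV<\dim\calW$, and we are in the first case.
\end{proof}

The second fact is that a cuspidal group has a cuspidal family of maximal dimension at every neat level. This is essentially contained in \cite{Urb11}. We prove it in the form that we need.

\begin{Proposition}\label{Proposition: existence}
Suppose that $G$ is cuspidal. There are $\nu\in X_{\Q}$ and a progression $\Lambda\subset X$ such that $H^\bullet(\kappa,S(\nu,\Sigma_G))\neq0$ for all $\kappa\in\Lambda$.
\end{Proposition}
\begin{proof}
Fix a strictly dominant $\lambda_1\in X$ that is not parallel to any of the finitely many hyperplanes excluded in Lemma \ref{Lemma: cuspidal} and Corollary \ref{Corollary: multiplicity}. Let $\lambda=a\lambda_1$ with $a$ a large integer, and let $d$ be the number of positive roots.

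Since $G$ is cuspidal, Harder's Gauss--Bonnet formula \cite{Har71} gives $\chi(Y)\neq0$. Together with Weyl's dimension formula, this yields
\[
\dim H^\bullet(Y,V_\lambda)\geq|\chi(Y)|\dim V_\lambda\gg a^d .
\]
Each $Y_M$ has the homotopy type of a finite complex, and its cuspidal cohomology injects into its cohomology. For $M\neq G$ we therefore have
\[
\dim H^\bullet_{\cusp}(Y_M,V^M_{w\cdot\lambda})=O(\dim V^M_{w\cdot\lambda})=O(a^{d-1}).
\]
Summing \eqref{eq: multiplicity} over $u$ and $i$, we conclude that for large $a$ there is a $u$ with $c^{q_G}(\lambda,u)\neq0$.

By Lemma \ref{Lemma: cuspidal}, the characters $u\,p^{y\cdot\lambda-\lambda}$ with $y\in W$ all have type $\Sigma_G$. The character in the term $(M,w,v)$ of \eqref{eq: multiplicity} is $v(u\,p^{y\cdot\lambda-\lambda})$ with $y=v^{-1}w$, so it also has type $\Sigma_G$. If $M\neq G$, this type does not contain $\Sigma_M$, and the term vanishes by \eqref{eq: centre}. Thus $H^\bullet_{\cl}(\lambda,u)$ is non-zero and lies in the single degree $q_G$.

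Taking Euler characteristics in Theorem \ref{Theorem: BGG}, we find a $y\in W$ such that $\kappa_0=y\cdot\lambda$ and $u_0=u\,p^{y\cdot\lambda-\lambda}$ satisfy $e(\kappa_0,u_0)\neq0$. Put $\nu=\slo(u_0)$. By Lemma \ref{Lemma: local}, in every weight of a ball around $\kappa_0$ there occurs a character of slope $\nu$ whose type is contained in $\Sigma_G$. By \eqref{eq: centre}, its type equals $\Sigma_G$.
\end{proof}

\section{The critical Eisenstein components}

We now assume (H1) and (H2). Among the cuspidal standard Levi subgroups different from $G$, we fix one, $M$, for which $\dim\fa_M$ is \textit{minimal}.

\subsection{Two families in adjacent degrees}

\begin{Lemma}\label{Lemma: root}
There is a root $\beta\in\Delta\smallsetminus\Delta_M$ that does not lie in $\fa_M$.
\end{Lemma}
\begin{proof}
Otherwise, every element of the non-empty set $\Delta\smallsetminus\Delta_M$ is orthogonal to $\Delta_M$ and fixed by the Galois group. This set is then a Galois-stable union of connected components of the Dynkin diagram. By (H1) it is all of $\Delta$. Hence $M$ is a torus, the Galois group acts trivially on $\Delta$, and the adjoint group of $G$ is split.

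Let $L$ be the standard Levi subgroup attached to a single simple root. It is different from $G$, since the rank is at least two. It is cuspidal, since $L/A_L$ is isogenous to $\SL_2\times(Z_G^\circ/A_G)$. As $\dim\fa_L=\dim\fa_M-1$, this contradicts the choice of $M$.
\end{proof}

Fix such a $\beta$. Let $w_0$ and $w_{0,M}$ be the longest elements of $W$ and $W_M$, and put
\[
\alpha:=-w_0\beta\in\Delta,\qquad s:=s_\alpha,\qquad w_1:=w_{0,M}w_0,\qquad w_2:=w_1s .
\]

\begin{Lemma}\label{Lemma: Weyl}
The following statements hold.
\begin{enumerate}
\item We have $w_1,w_2\in W^M$ and $\ell(w_2)=\ell(w_1)-1$.
\item The root $\alpha$ does not vanish identically on $w_2^{-1}\fa_M$.
\item There is a non-empty open cone $Q$ in the dominant chamber of $X_{\R}$ such that $w_1,w_2\in W^M(\lambda)$ whenever $\lambda+\rho\in Q$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The element $w_1$ is the longest element of $W^M$. The root $w_1\alpha=-w_{0,M}\beta$ is negative, so $\ell(w_2)=\ell(w_1)-1$. It is not a root of $M$. For $\gamma\in\Delta_M$, the positive root $w_1^{-1}\gamma$ is thus different from $\alpha$, and $w_2^{-1}\gamma=sw_1^{-1}\gamma$ is positive. This proves part 1. Part 2 holds because $w_2\alpha=w_{0,M}\beta$ is not a root of $M$.

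For part 3, choose $\lambda_0\in X$ with $\langle\lambda_0,\alpha^\vee\rangle=0$ and $\langle\lambda_0,\gamma^\vee\rangle>0$ for the other simple roots $\gamma$. Then $w_1\lambda_0=w_2\lambda_0$. The weight $\lambda_0^*=-w_0\lambda_0$ is dominant, and $\beta$ is the only positive root orthogonal to it. For $\gamma\in\Delta\smallsetminus\Delta_M$ we have
\[
(\pr_M(w_1\lambda_0),\gamma)=-(\lambda_0^*,\pr_M\gamma)=-\frac{1}{\#\Gamma_M}\sum_{g\in\Gamma_M}(\lambda_0^*,g\gamma).
\]
Each $g\gamma$ is a positive root. They are not all equal to $\beta$, because $\beta$ is not fixed by $\Gamma_M$. The displayed number is therefore negative. The strict inequalities $(\pr_M(w_j\eta),\gamma)<0$, for $j=1,2$ and $\gamma\in\Delta\smallsetminus\Delta_M$, thus define an open cone of vectors $\eta$ that contains $\lambda_0$. We take $Q$ to be its intersection with the open dominant chamber.
\end{proof}

Put $q:=q_M+\ell(w_1)$.

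\begin{Proposition}\label{Proposition: two families}
There are a progression $\Lambda\subset X$, an integer $m>0$ and a set of the form $S=S(\nu_1,w_1^{-1}\Sigma_M)$ such that, for all $\kappa\in\Lambda$,
\[
h^i(\kappa,S)=\begin{cases}m&\text{if }i=q,\\0&\text{otherwise,}\end{cases}
\qquad\qquad
h^i(s\cdot\kappa,sS)=\begin{cases}m&\text{if }i=q-1,\\0&\text{otherwise.}\end{cases}
\]
\end{Proposition}
\begin{proof}
Proposition \ref{Proposition: existence}, applied to $M$, gives a set $S_M=S(\nu,\Sigma_M)$ such that $H_M^\bullet(\mu,S_M)\neq0$ for all $\mu$ in some progression. Put $S=w_1^{-1}S_M$, so that $sS=w_2^{-1}S_M$. The dot action of $W$ sends progressions to progressions. Applying Lemma \ref{Lemma: constancy} once to $M$ and twice to $G$, we obtain a progression $\Lambda$ on which the functions
\[
\kappa\mapsto h^i_M(w_1\cdot\kappa,S_M),\qquad\kappa\mapsto h^i(\kappa,S),\qquad\kappa\mapsto h^i(s\cdot\kappa,sS)
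\]
are all constant, the first being non-zero for some $i$.

By Proposition \ref{Proposition: bounded slope} for $M$, we have $h^i_M(\mu,S_M)=c^i_M(\mu,S_M)$ for almost all $M$-dominant $\mu$, and this number vanishes for $i\neq q_M$. Hence there is an $m>0$ such that $c_M^{q_M}(\mu,S_M)=m$ for almost all $M$-dominant $\mu\in w_1\cdot\Lambda$.

Choose $\lambda_1\in\Lambda$ and $\lambda_2\in s\cdot\Lambda$ with $\lambda_j+\rho\in Q$, outside the finitely many hyperplanes excluded by this statement and by Proposition \ref{Proposition: bounded slope}. For $j=1,2$, we have $w_j\in W^M(\lambda_j)$ by Lemma \ref{Lemma: Weyl}, and $w_j\cdot\lambda_j$ is an $M$-dominant element of $w_1\cdot\Lambda$. Proposition \ref{Proposition: bounded slope} for $G$ gives
\[
h^i(\lambda_j,w_j^{-1}S_M)=c_M^{i-\ell(w_j)}(w_j\cdot\lambda_j,S_M).
\]
The right-hand side is $m$ for $i=q_M+\ell(w_j)$ and zero otherwise. This determines the remaining two constant functions.
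\end{proof}

The formulas of Proposition \ref{Proposition: two families} hold on the whole of $\Lambda$. We shall use the second one when $\kappa$ is dominant, so that $s\cdot\kappa$ is not.

\subsection{Critical refinements}
Let $\nu_2=s\nu_1$ be the slope of the elements of $sS$. For $k\geq0$, put
\[
S_k:=\{u'p^{(k+1)\alpha}:\ u'\in sS\}.
\]
The elements of $S_k$ have slope $\nu_2+(k+1)\alpha$. Fix an integer $c$ that exceeds the absolute values of $\langle\nu_2,\alpha^\vee\rangle$, of $\langle\nu_2,\xi\rangle$ for all $\xi\in\Sigma$, and of $\langle\nu_j,\varpi_\gamma^\vee\rangle$ for $j=1,2$ and all $\gamma\in\Delta$.

\begin{Proposition}\label{Proposition: critical}
Let $\lambda\in\Lambda$ satisfy $\langle\lambda,\gamma^\vee\rangle\geq c$ for all $\gamma\in\Delta$, and put $k=\langle\lambda,\alpha^\vee\rangle$.
\begin{enumerate}
\item We have $h^{q-1}(\lambda,S_k)=h^q(\lambda,S_k)=m$, and $h^i(\lambda,S_k)=0$ in all other degrees. The map $H^q(\lambda,S_k)\rightarrow H^q_{\cl}(\lambda,S_k)$ is an isomorphism. In particular, $\calE$ has a classical point of weight $\lambda$ with character in $S_k$.
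\item No point of weight $\lambda$ with character in $S_k$ lies on a component of $\calE$ of dimension $\dim\calW$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Lemma \ref{Lemma: intertwining} and the first part of Corollary \ref{Corollary: control} give
\[
h^i_{\cl}(\lambda,S_k)=h^i_{\cl}(\lambda,S)=h^i(\lambda,S).
\]
By Proposition \ref{Proposition: two families}, the space $H^\bullet_{\cl}(\lambda,S_k)$ therefore has dimension $m$ and lies in degree $q$, while $H^\bullet(s\cdot\lambda,sS)$ has dimension $m$ and lies in degree $q-1$.

For $\gamma\neq\alpha$ we have $\langle\nu_2+(k+1)\alpha,\varpi_\gamma^\vee\rangle=\langle\nu_2,\varpi_\gamma^\vee\rangle<c$. The second part of Corollary \ref{Corollary: control} thus applies to all elements of $S_k$, and gives an exact sequence
\[
\cdots\rightarrow H^i(s\cdot\lambda,sS)\rightarrow H^i(\lambda,S_k)\rightarrow H^i_{\cl}(\lambda,S_k)\rightarrow H^{i+1}(s\cdot\lambda,sS)\rightarrow\cdots .
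\]
The only connecting map with non-zero source has target $H^{q+1}(s\cdot\lambda,sS)=0$. Hence
\[
H^{q-1}(\lambda,S_k)\simeq H^{q-1}(s\cdot\lambda,sS),\qquad H^q(\lambda,S_k)\simeq H^q_{\cl}(\lambda,S_k),
\]
and the other groups vanish. The second isomorphism is induced by $D_\lambda\rightarrow V_\lambda$, so it is Hecke equivariant. This proves part 1.

For part 2, let $u=u'p^{(k+1)\alpha}\in S_k$ and $\xi\in\tau(u)$. Taking the valuation of $u(\xi)$ gives
\[
\langle\nu_2,\xi\rangle+(k+1)\langle\alpha,\xi\rangle=0 .
\]
Since $k\geq c$, the integer $\langle\alpha,\xi\rangle$ is zero. Then $u'(\xi)=u(\xi)$, so $\xi\in\tau(u')=w_2^{-1}\Sigma_M$. Thus $\tau(u)$ lies in $w_2^{-1}\fa_M\cap\ker\alpha$. By Lemma \ref{Lemma: Weyl}, this space has dimension $\dim\fa_M-1$. By the minimality of $\dim\fa_M$, it contains no set $w^{-1}\Sigma_L$ with $L\neq G$ cuspidal.

Proposition \ref{Proposition: criterion} therefore applies to $(\lambda,u)$ for every $u\in S_k$. It shows that the non-zero numbers among the $e(\lambda,u)$ all have the same sign. By part 1, their sum is
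\[
e(\lambda,S_k)=(-1)^{q-1}m+(-1)^qm=0 .
\]
Hence every $e(\lambda,u)$ vanishes, and the first case of Proposition \ref{Proposition: criterion} holds for every $u\in S_k$.
\end{proof}

\subsection{The components}
The set $\{\langle\lambda,\alpha^\vee\rangle:\lambda\in\Lambda\}$ is a residue class in $\Z$. Its elements $k\geq c$ form the arithmetic progression of Theorem \ref{Theorem: summary}.

\begin{Theorem}\label{Theorem: components}
There is a constant $b>0$ with the following property. For every $k$ in this arithmetic progression, $\calE$ has an irreducible component $\calC_k$ of dimension $\dim\calW-1$ that lies over $\calW_k$, has a Zariski dense set of classical points, and satisfies $v_p(U_p)\geq(k+1)/b$ everywhere. In particular, $\calE$ has infinitely many irreducible components.
\end{Theorem}
\begin{proof}
Put $r=\dim\calW$. Choose $\kappa_0\in\Lambda$ with $\langle\kappa_0,\alpha^\vee\rangle=k$. Take $h\geq\langle\nu_2+(k+1)\alpha,\xi_+\rangle$ and a ball $\Omega$ around $\kappa_0$ such that $\calE_{\Omega,h}$ is finite over $\Omega$. In the coordinate $z$ on $\Omega$, the space $\Omega_k:=\Omega\cap\calW_k$ is given by $\langle z,\alpha^\vee\rangle=0$. It is a polydisc of dimension $r-1$. Let
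\[
\Xi:=\{\lambda\in\Lambda\cap\Omega_k:\ \langle\lambda,\gamma^\vee\rangle\geq c\text{ for all }\gamma\in\Delta\}.
\]
This set is Zariski dense in $\Omega_k$. Indeed, $\Lambda\cap\Omega_k$ contains the Zariski dense set $\kappa_0+N'(X\cap\ker\alpha^\vee)$ for some $N'\geq1$. If $\mu$ belongs to the latter set and $\lambda_0$ is as in the proof of Lemma \ref{Lemma: Weyl}, then $\mu+N'p^a\lambda_0$ lies in $\Xi$ for large $a$ and tends $p$-adically to $\mu$.

For each $\lambda\in\Xi$, Proposition \ref{Proposition: critical} provides a classical point $x_\lambda$ of weight $\lambda$ with character in $S_k$. These points lie in the affinoid $\calE_{\Omega,h}$, which has finitely many irreducible components. Since $\Omega_k$ is irreducible, one of these components, $\calZ$, contains $x_\lambda$ for all $\lambda$ in a subset $\Xi'\subset\Xi$ that is still Zariski dense in $\Omega_k$. The weight map is finite on $\calZ$, so the Zariski closure of $\{x_\lambda:\lambda\in\Xi'\}$ has dimension at least $r-1$. On the other hand, $\dim\calZ\leq r-1$ by the second part of Proposition \ref{Proposition: critical}. Hence $\dim\calZ=r-1$, and these points are Zariski dense in $\calZ$.

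Let $\calC_k$ be the irreducible component of $\calE$ that contains $\calZ$. It has the same dimension as $\calZ$, and $\calZ$ is Zariski dense in it \cite[\S 2.2]{Con99}. The classical points $x_\lambda$ with $\lambda\in\Xi'$ are therefore Zariski dense in $\calC_k$. They lie over the closed subspace $\calW_k$, so all of $\calC_k$ does. Since the $\calW_k$ are pairwise disjoint, so are the $\calC_k$.

It remains to bound the slope. By Lemma \ref{Lemma: Weyl}, there is a $\xi_0\in w_2^{-1}\Sigma_M$ with $\langle\alpha,\xi_0\rangle\neq0$. Put $b=\max_{\gamma\in\Delta}|\langle\gamma,\xi_0\rangle|$, which does not depend on $k$. The analytic function $U_{\xi_0}^n$ takes the value $p^{n(k+1)\langle\alpha,\xi_0\rangle}$ at every $x_\lambda$, and hence at every point $x$ of $\calC_k$. By \eqref{eq: integrality}, the slope of $x$ is $\sum_\gamma a_\gamma\gamma$ with all $a_\gamma\geq0$. Consequently,
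\[
k+1\leq\Bigl|\sum_{\gamma}a_\gamma\langle\gamma,\xi_0\rangle\Bigr|\leq b\sum_\gamma a_\gamma\leq b\sum_\gamma a_\gamma\langle\gamma,\xi_+\rangle=b\,v_p(U_p(x)).\qedhere
\]
\end{proof}

\begin{Remark}
\normalfont The smallest cases are as follows. For $\GL_2$ over an imaginary quadratic field, $M$ is the diagonal torus and $(q-1,q)=(1,2)$. For $\GL_3$, we have $M\simeq\GL_2\times\GL_1$ and $(q-1,q)=(2,3)$. For $\GSp_4$, either maximal Levi subgroup can be used, and $(q-1,q)=(3,4)$.
\end{Remark}

We finish by verifying the hypotheses for the groups named in the introduction.

\begin{Corollary}\label{Corollary: examples}
The eigenvariety of any neat tame level has infinitely many irreducible components in each of the following cases.
\begin{enumerate}
\item The group $G$ is split over $\Q$, its adjoint group is simple of rank at least two, and $p$ is arbitrary. This includes $\GL_n$ for $n\geq3$ and $\GSp_{2g}$ for $g\geq2$.
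\item We have $G=\Res_{F/\Q}H$, where $F$ is an imaginary quadratic field in which $p$ splits and $H$ is a split reductive group with simple adjoint group. This includes $H=\GL_n$ for $n\geq2$.
\item The group $G$ is the unitary group of an isotropic Hermitian space of dimension at least three over such a field $F$.
\end{enumerate}
\end{Corollary}
\begin{proof}
In each case $G$ is split over $\Q_p$ and satisfies (H1). The group $(Z_G/A_G)(\R)$ is compact, because $\C^\times/\R^\times$ is. In the first two cases, a maximal torus of a rational Borel subgroup is cuspidal for the same reason. In the third case, the stabiliser of an isotropic line has Levi subgroup $\Res_{F/\Q}\GL_1\times G'$ with $G'$ a unitary group. This is cuspidal, since every real unitary group has a compact maximal torus. Thus (H2) holds, and Theorem \ref{Theorem: components} applies.
\end{proof}

\end{document}
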